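\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ga}{\Gamma}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\bG}{\mathbf{G}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{Finiteness Properties and Grothendieck Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct residually finite groups $\Ga_\infty<\Ga_1<\Ga_2<\cdots$ such that every inclusion induces an isomorphism of profinite completions, $\Ga_\infty$ has a finite classifying space, and $\Ga_n$ is of type $F_n$ but not $F_{n+1}$. Thus one profinite group is the completion of groups of all finiteness lengths. We also show that the finiteness lengths in a Grothendieck pair can be prescribed at will, and that Grothendieck's problem has a negative answer for groups with finite classifying spaces.
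\end{abstract}

\maketitle

\section{Introduction}

How much can the finiteness properties of residually finite groups vary when their profinite completion is fixed? A group $\Ga$ is of type $F_n$ if it has a classifying complex with finite $n$-skeleton, and of type $F$ if it has a finite one. Its {\bf finiteness length} $\phi(\Ga)\in\{0,1,\ldots,\infty\}$ is the supremum of the $n$ for which it is of type $F_n$. Our examples will be nested, so we use the following terminology.

\begin{definition}
A homomorphism is a {\bf profinite equivalence} (resp.\ a {\bf pro-$p$ equivalence}) if it induces an isomorphism of profinite (resp.\ pro-$p$) completions. A {\bf Grothendieck chain} is an ascending sequence of countable residually finite groups whose inclusions are profinite equivalences. A chain with two terms is a {\bf Grothendieck pair}.
\end{definition}

Lubotzky \cite[Theorem 2.1]{Lu} found, for each finite $n$, residually finite groups of finiteness lengths $0,1,\ldots,n$ with a common profinite completion. That completion changes with $n$, the length $\infty$ does not occur, and the isomorphisms come from rearranging the factors of a profinite product rather than from maps between the groups.

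Grothendieck \cite{Gr} asked whether a profinite equivalence of finitely presented residually finite groups must be an isomorphism. Platonov and Tavgen' \cite{PT} gave finitely generated counterexamples, and Bridson and Grunewald \cite{BG} finitely presented ones; see also \cite{BR}. We know of no earlier proper Grothendieck pair in which both groups are shown to be of type $F_3$. Infinite families with a common completion have been found among finitely presented subgroups of a fixed group \cite{Br}, among groups of type $F$ \cite{Pi}, and among groups of type $FP$ \cite{Va}.

We prove that all lengths occur at once, and along inclusions.

\begin{thm}\label{main}
There is a Grothendieck chain
\[
\Ga_\infty<\Ga_1<\Ga_2<\Ga_3<\cdots
\]
in which $\Ga_\infty$ is of type $F$ and $\phi(\Ga_n)=n$ for every $n\ge1$. Its union $\Ga_0$ is residually finite, has the same profinite completion, and satisfies $\phi(\Ga_0)=0$.
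\end{thm}

When only finitely many lengths are involved, they can appear in any order.

\begin{thm}\label{pattern}
Let $n_1,n_2,\ldots$ be a sequence in $\{0,1,\ldots,\infty\}$ which takes finitely many values. There is a strictly ascending Grothendieck chain of torsion-free groups $D_1<D_2<\cdots$ with $\phi(D_j)=n_j$ for all $j$, and with $D_j$ of type $F$ whenever $n_j=\infty$.
\end{thm}

\begin{cor}
For all $0\le r,s\le\infty$ there is a proper Grothendieck pair $D<D'$ with $\phi(D)=r$ and $\phi(D')=s$. There is also one in which both groups are of type $F$.
\end{cor}

Both theorems rest on a construction which turns pro-$3$ equivalences into profinite ones. The prime $3$ is chosen for numerical convenience.

\begin{thm}\label{transfer}
Let $A_1\le\cdots\le A_k$ be finitely generated residually-$3$ groups whose inclusions are pro-$3$ equivalences. There is a Grothendieck chain $G_1\le\cdots\le G_k$ with $A_i\le G_i$ and $\phi(G_i)=\phi(A_i)$. The group $G_i$ is torsion-free, or of type $F$, if $A_i$ is. If $A_1\simeq A_k$, one can arrange that $G_1\simeq G_k$.
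\end{thm}

The construction is given in \S2. We apply it in \S3 to subgroups of products of free groups, which gives Theorem \ref{pattern}. In \S4 we prove Theorem \ref{main} by applying it to congruence subgroups of the groups $\SL_2(\calo_S)$ used in \cite{Lu}, and to a quaternionic lattice inside one of them. Pro-$p$ equivalences between quaternionic lattices in characteristic $p$ were recently obtained, by other methods, by Kharlampovich and Vdovina \cite{KV}; their lattices have different profinite completions. In \S5 we discuss what remains open.

\section{HNN extensions and pro-$3$ completions}

Call a countable group $X$ {\bf admissible} if it is residually a finite $3$-group and $H_1(X,\bbf_3)$ is finite. A {\bf marking} is a homomorphism $\pi\colon B\to A$ of admissible groups such that $\pi(B)$ maps onto every finite quotient of $A$. A morphism from $\pi$ to $\pi'\colon B'\to A'$ is a pair of homomorphisms $B\to B'$, $A\to A'$ making a commutative square. We prove a more flexible form of Theorem \ref{transfer}.

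\begin{thm}\label{functor}
There is a functor $\pi\mapsto G(\pi)$ from markings to countable groups with the following properties.
\begin{enumerate}
\item[(a)] $G(\pi)$ is residually finite and contains $A$. It is torsion-free if $A$ and $B$ are.
\item[(b)] If $B$ is of type $F$, then $\phi(G(\pi))=\phi(A)$, and $G(\pi)$ is of type $F$ if $A$ is. If $B$ is not finitely generated, neither is $G(\pi)$.
\item[(c)] A morphism consisting of two pro-$3$ equivalences induces an injective profinite equivalence $G(\pi)\to G(\pi')$.
\end{enumerate}
\end{thm}

The plan is to impose relations which force $A$ and $B$ to become $3$-groups in every finite quotient. We first do this for a single element. The argument considers an extremal prime, in the spirit of Higman \cite{Hi}.

Let $\Sigma(m)$ be the principal congruence subgroup of level $m$ in $\SL_3(\bbz)$, and put $\Sigma=\Sigma(3)$. This group is torsion-free, hence of type $F$ \cite{BS}. With $e_{ij}$ denoting the elementary matrices, let
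\[
u=e_{12}(3),\qquad w_\pm=e_{12}(3)\,e_{21}(\pm3).
\]
These elements lie in the upper left copy of $\SL_2(\bbz)$. As $2\times2$ matrices, $w_+$ and $w_-$ have traces $11$ and $-7$, so their characteristic polynomials have discriminants $9\cdot13$ and $9\cdot5$.

\begin{lemma}\label{sigma}
{\rm(a)} Each of $u,w_+,w_-$ has order $3^n$ modulo $\Sigma(3^{n+1})$, and generates a closed subgroup of $\Sigma$ in the $3$-adic topology.

{\rm(b)} Let $f$ be a homomorphism from $\Sigma$ to a finite group. If $f(u)$, $f(w_+)$ and $f(w_-)$ have the same order, then this order is a power of $3$.
\end{lemma}

\begin{proof}
(a) The three elements lie in $\Sigma(3)\setminus\Sigma(9)$, which gives their orders. The closure of $\langle u\rangle$ is $e_{12}(3\bbz_3)\cap\Sigma=\langle u\rangle$. The closure of $\langle w_\pm\rangle$ is an abelian subgroup of the free group $\Sigma\cap\SL_2(\bbz)$, so it is generated by a hyperbolic element $y$. The $2\times2$ trace of $y$ is congruent to $2$ modulo $9$, hence at least $7$ in absolute value. Proper powers of $y$ therefore have trace at least $47$ in absolute value, and so $\langle y\rangle=\langle w_\pm\rangle$.

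(b) By the congruence subgroup property \cite{BLS}, $f$ extends continuously to
\[
\hat\Sigma=\Sigma_3\times\prod_{q\ne3}\SL_3(\bbz_q),
\]
where $\Sigma_3$ is a pro-$3$ group. For a prime $q\neq3$, let $q^{k(q)}$ be the $q$-part of the order of $f(u)$. The $q$-part of $u$ in $\hat\Sigma$ is $e_{12}(3)\in\SL_3(\bbz_q)$, so $f$ kills $e_{12}(q^{k(q)}\bbz_q)$. It then kills the normal closure of this subgroup in $\SL_3(\bbz_q)$, which is the principal congruence subgroup of level $q^{k(q)}$. Thus $f$ factors through
\[
\Sigma_3\times\prod_{q\ne3}\SL_3(\bbz/q^{k(q)}).
\]
Suppose that $k(q)>0$ for some $q\ne3$, and take the largest such $q$. Put $w=w_+$ if $q\ne13$, and $w=w_-$ if $q=13$. The $2\times2$ matrix $w$ has distinct eigenvalues modulo $q$, so its order modulo $q^{k(q)}$ divides $q^{k(q)-1}(q^2-1)$. For a prime $r<q$, its order modulo a power of $r$ divides a power of $r$ times $r^2-1$. This is prime to $q$, since $q\mid r^2-1$ would force $(r,q)=(2,3)$. Hence $q^{k(q)}$ does not divide the order of $f(w)$, a contradiction.
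\end{proof}

We now define $G(\pi)$. Take three copies $B_1,B_2,B_3$ of $B$, and write $g_i$ for the copy of $g\in B$ in $B_i$. Let $H=B_1*\langle z\rangle$, with $z$ of infinite order, and let $B_2$ act on $H$ by
\begin{equation}\label{action}
g_2\,g'_1\,g_2^{-1}=g'_1,\qquad g_2\,z\,g_2^{-1}=z\,g_1\qquad(g,g'\in B).
\end{equation}
This is a variant of the mitosis relation of \cite{BDH}. Its purpose here is to put the whole coset $zB_1$ into one conjugacy class. Put
\[
V=(H\rtimes B_2)\times B_3\times A\times\Sigma,
\]
and let $G(\pi)$ be obtained from $V$ by adjoining $t_1,\ldots,t_6$ subject to the following relations, for all $g\in B$:
\begin{equation}\label{hnn}
\begin{gathered}
t_1zt_1^{-1}=z,\qquad t_1g_1t_1^{-1}=g_1g_3,\\
t_2g_3t_2^{-1}=g_2,\qquad t_3g_3t_3^{-1}=g_3\,\pi(g),\\
t_4ut_4^{-1}=z,\qquad t_5ut_5^{-1}=w_+,\qquad t_6ut_6^{-1}=w_-.
\end{gathered}
\end{equation}
The letter $t_1$ conjugates $H$ onto the graph of the homomorphism $\rho\colon H\to B_3$ given by $z\mapsto1$, $g_1\mapsto g_3$. So each $t_j$ induces an isomorphism $\theta_j\colon C_j\to C'_j$ between subgroups of $V$, and $G(\pi)$ is a multiple HNN extension of $V$ with edge groups $H,B,B,\bbz,\bbz,\bbz$. It is clearly functorial in $\pi$.

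\begin{lemma}\label{forcing}
In every finite quotient of $G(\pi)$, the images of $B_1,B_2,B_3$ and $A$ are $3$-groups.
\end{lemma}

\begin{proof}
We compute in the finite quotient. By Lemma \ref{sigma}(b), $u$ is a $3$-element. Hence so are its conjugates $z$, $zg_1$ and $zg_1g_3$, for every $g\in B$. As $g_3$ commutes with $zg_1$, it is a $3$-element. So are its conjugates $g_2$ and $g_3\pi(g)$, and therefore also $\pi(g)$. Since $\pi$ is a marking, this deals with $B_2$, $B_3$ and $A$. Finally, $g_2=1$ implies $g_1=1$ by \eqref{action}, so the image of $B_1$ is a quotient of the image of $B_2$.
\end{proof}

\subsection*{Proof of Theorem \ref{functor}}

(a) Only residual finiteness needs proof. We use Baumslag's method of compatible filtrations \cite{Ba2}. For a group $X$, let $W_n(X)$ be generated by all $3^n$-th powers and the $(n+1)$-st term of the lower central series. If $X$ is admissible, these subgroups have finite index and trivial intersection, and they define the pro-$3$ topology. The group $H$ is admissible, because a free product of residually-$3$ groups is residually-$3$ \cite{Gru}. By \eqref{action}, $W_n(B_2)$ acts trivially on $H/W_n(H)$. Hence
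\[
V_n=\big(W_n(H)\rtimes W_n(B_2)\big)\times W_n(B_3)\times W_n(A)\times\Sigma(3^{n+1})
\]
is a descending sequence of finite index normal subgroups of $V$, with trivial intersection.

Let $C$ be any one of the subgroups $C_j,C'_j$. We claim that
\begin{equation}\label{compat}
C\cap V_n=W_n(C)\qquad\text{and}\qquad\bigcap_nCV_n=C.
\end{equation}
For $\langle u\rangle$ and $\langle w_\pm\rangle$ this is Lemma \ref{sigma}(a). The other subgroups are $H$, $B_2$, $B_3$, the graphs of $\rho$ and $\pi$, and the retract $\langle z\rangle$ of $H$. For them the first equality holds because homomorphisms map $W_n$ into $W_n$. For the second, identify $V$ as a set with $H\times B_2\times B_3\times A\times\Sigma$. The topology defined by the $V_n$ is then a product of Hausdorff topologies, and $\rho$, $\pi$ and the retraction $H\to\langle z\rangle$ are continuous. So each of these subgroups is closed, which proves \eqref{compat}.

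By the first equality, the $\theta_j$ induce isomorphisms between subgroups of $V/V_n$. Thus $G(\pi)$ maps onto a multiple HNN extension of the finite group $V/V_n$, which is virtually free and so residually finite. By the second equality and $\bigcap V_n=1$, a given nontrivial reduced word remains nontrivial and reduced there when $n$ is large. Britton's lemma now shows that $G(\pi)$ is residually finite.

(b) Suppose that $B$ is of type $F$. Then all edge groups are of type $F$, and $V$ is the direct product of $A$ and a group of type $F$. We have $\phi(V)=\phi(A)$ by the formula
\begin{equation}\label{min}
\phi(X\times Y)=\min(\phi(X),\phi(Y))
\end{equation}
of \cite[Lemma 2.5]{Lu}. The usual graph of classifying spaces shows that $G(\pi)$ is of type $F_n$, or $F$, if $V$ is. Conversely, if the fundamental group of a finite graph of groups and all its edge groups are of type $F_n$, then so are its vertex groups \cite{HW}. Hence $\phi(G(\pi))=\phi(A)$.

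Now suppose that $B$ is not finitely generated. For a finitely generated subgroup $B^\circ<B$, let $V^\circ<V$ be obtained by replacing each $B_i$ with $B_i^\circ$, and let $G^\circ=\langle V^\circ,t_1,\ldots,t_6\rangle$. Since $\theta_j(C_j\cap V^\circ)=C'_j\cap V^\circ$, Britton's lemma gives $G^\circ\cap V=V^\circ$. So $G(\pi)$ is the directed union of the proper subgroups $G^\circ$, and is not finitely generated.

(c) Use the given morphism to identify the pro-$3$ completions of $B$ and $B'$ with one group $\mathcal B$, and those of $A$ and $A'$ with one group $\mathcal A$. Then $\pi$ and $\pi'$ induce the same continuous map $\mathcal B\to\mathcal A$. We show that
\[
\Hom(G(\pi'),Q)\longrightarrow\Hom(G(\pi),Q)
\]
is bijective for every finite group $Q$.

Let $f\colon G(\pi)\to Q$. By Lemma \ref{forcing}, its restrictions to $B_1,B_2,B_3$ and $A$ extend continuously to three copies of $\mathcal B$ and to $\mathcal A$. Apart from the relations of the groups $B_i$, $A$ and $\Sigma$, the defining relations of $G(\pi)$ are \eqref{action}, \eqref{hnn} and the commutation of the four direct factors of $V$. Evaluated in $Q$, each of these is an identity between continuous functions of variables in $\mathcal B$ and $\mathcal A$. It holds on the dense subgroups $B$ and $A$, hence everywhere, and in particular on $B'$ and $A'$. Keeping the images of $z$, $\Sigma$ and the $t_j$, we obtain an extension of $f$ to $G(\pi')$.

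By Lemma \ref{forcing} applied to $\pi'$, any extension of $f$ is continuous for the pro-$3$ topologies of the $B'_i$ and $A'$. The extension is therefore unique. So $G(\pi)\to G(\pi')$ is a profinite equivalence, and it is injective because $G(\pi)$ is residually finite.\qed

\medskip

To apply the theorem to a chain of groups we need compatible markings. Recall that a homomorphism which is onto on $H_1(-,\bbf_3)$ is onto on pro-$3$ completions. Between free groups of the same finite rank, such a homomorphism is a pro-$3$ equivalence, since finitely generated pro-$3$ groups are Hopfian.

\begin{lemma}\label{lift}
Let $A_1\le\cdots\le A_k$ be as in Theorem \ref{transfer}. There are free groups $\Phi_1\le\cdots\le\Phi_k$ of the same finite rank, whose inclusions are pro-$3$ equivalences, and a homomorphism $\pi\colon\Phi_k\to A_k$ with $\pi(\Phi_i)=A_i$ for all $i$.
\end{lemma}

\begin{proof}
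Choose a finite subset of $A_k$ containing a generating set of each $A_i$, and let $\Phi_k$ be free on it. Suppose that $\Phi_{i+1}$ has been constructed, with a basis whose image contains generating sets of $A_1,\ldots,A_{i+1}$. We have
\[
A_{i+1}=A_i\cdot A_{i+1}^3[A_{i+1},A_{i+1}].
\]
So each basis element can be multiplied by an element of $\Phi_{i+1}^3[\Phi_{i+1},\Phi_{i+1}]$ to make its image lie in $A_i$. Do this, leaving unchanged the elements whose images already lie in $A_i$, and let $\Phi_i$ be generated by the resulting elements. They map to a basis of $H_1(\Phi_{i+1},\bbf_3)$, so they form a basis of $\Phi_i$, and $\Phi_i\to\Phi_{i+1}$ is a pro-$3$ equivalence. Their images contain generating sets of $A_1,\ldots,A_i$, which completes the induction.
\end{proof}

\subsection*{Proof of Theorem \ref{transfer}}

Take the groups $\Phi_i$ of Lemma \ref{lift}, of rank $d$, and another free group $\Psi$ of rank $d$. Let $\pi_i\colon\Phi_i*\Psi\to A_i$ agree with $\pi$ on $\Phi_i$ and be trivial on $\Psi$, and put $G_i=G(\pi_i)$. Theorem \ref{functor} gives all the assertions except the last.

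If $\mathbf x$ and $\mathbf y$ are generating $d$-tuples of a group, then the $2d$-tuples $(\mathbf x,\mathbf 1)$, $(\mathbf x,\mathbf y)$, $(\mathbf 1,\mathbf y)$ and $(\mathbf y,\mathbf 1)$ are Nielsen equivalent. So if $A_1\simeq A_k$, the markings $\pi_1$ and $\pi_k$ are isomorphic, and $G_1\simeq G_k$.\qed

\section{Subgroups of products of free groups}

The input for Theorem \ref{pattern} is the following proposition. For $r\ge1$ we use a group of Stallings--Bieri type, extended by an element which reverses the defining character. For $r=0$ we use a fibre product, as in \cite{PT} and \cite{BR}.

\begin{prop}\label{triple}
For every integer $r\ge0$ there are admissible groups $X<N<Y$ such that both inclusions are pro-$3$ equivalences, $\phi(N)=r$, and $X\simeq Y$ is a finite direct product of finitely generated free groups.
\end{prop}

\begin{proof}
For the equivalences and for admissibility, it suffices to check that $X\to Y$ is a pro-$3$ equivalence and that $H_1(X,\bbf_3)\to H_1(N,\bbf_3)$ is onto.

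Let first $r\ge1$, and put $n=r+1$. Let $\Phi$ be free on $a,b$, and put $c=baba^{-1}$. The words with even exponent sum in $a$ form a subgroup $\Phi^+$ with basis $a^2,b,c$. Define $\chi\colon\Phi^+\to\bbz$ by $\chi(a^2)=\chi(c)=0$ and $\chi(b)=1$. Conjugation by $a$ takes $\chi$ to $-\chi$. Put
\[
Y=\Phi^n,\qquad X=\langle a^2,c\rangle^n,\qquad
K=\Big\{(x_i)\in(\Phi^+)^n\ \Big|\ \sum\chi(x_i)=0\Big\}.
\]
The element $\alpha=(a,\ldots,a)$ normalizes $K$, and $\alpha^2\in X\le K$. Let $N=K\langle\alpha\rangle$.

The basis $b,a^2b,cb$ of $\Phi^+$ is sent to $1$ by $\chi$. So $K$ is the Bestvina--Brady group of the join of $n$ three-point sets. This join is homotopy equivalent to a nontrivial wedge of $(n-1)$-spheres, so $\phi(K)=n-1$ by \cite{BB}. As $[N:K]=2$, we get $\phi(N)=r$.

The elements $a^2,c$ form a basis of $H_1(\Phi,\bbf_3)$, so $X\to Y$ is a pro-$3$ equivalence. It remains to show that a homomorphism $f\colon N\to\bbf_3$ which kills $X$ is zero. Use subscripts to indicate the factors of $Y$, and put $d_{ij}=b_ib_j^{-1}$ for $i\ne j$. The kernel of $\chi$ is generated by the conjugates of $a^2$ and $c$ by powers of $b$. Hence $X$ and the $d_{ij}$ generate a subgroup containing $(\Ker\chi)^n$, and so they generate $K$. Now
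\[
\alpha^2\in X\qquad\text{and}\qquad
d_{ij}\cdot\alpha d_{ij}\alpha^{-1}=c_i\cdot d_{ij}c_j^{-1}d_{ij}^{-1}.
\]
Thus $2f(\alpha)=2f(d_{ij})=0$, and $f=0$.

Now let $r=0$. Let $J$ be the restricted wreath product $(\bbz/2)\wr(\bbz/2*\bbz/2)$. It is generated by three involutions and is not finitely presented \cite{Ba1}. Also $H_2(J,\bbf_3)=0$, since both the base group and $\bbz/2*\bbz/2$ are $\bbf_3$-acyclic. Write $J=\Phi/R$, where $\Phi$ is free on three elements $a,b,c$ mapping to those involutions. Put
\[
Y=\Phi\times\Phi,\qquad X=\langle a^2,b^2,c^2\rangle^2,\qquad
N=\{(x,y)\in Y\mid xR=yR\}.
\]
Then $X\le N$, and $X\to Y$ is a pro-$3$ equivalence. The group $N\simeq R\rtimes\Phi$ is not finitely generated, because $R$ is not the normal closure of a finite set. Moreover,
\[
H_1(N,\bbf_3)=R/R^3[R,\Phi]\ \oplus\ H_1(\Phi,\bbf_3),
\]
and by the five-term exact sequence the first summand embeds in $H_1(\Phi,\bbf_3)$. So $H_1(N,\bbf_3)$ has dimension at most $6$. The $6$-dimensional space $H_1(X,\bbf_3)$ injects into it, since it injects into $H_1(Y,\bbf_3)$. The map is therefore onto.
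\end{proof}

\subsection*{Proof of Theorem \ref{pattern}}

By inserting extra terms, to be discarded at the end, we may assume that $n_j\ne n_{j+1}$ for all $j$. Let $r$ be a finite value of the sequence. Proposition \ref{triple} and Theorem \ref{transfer} give a Grothendieck chain $L<M<L'$ of torsion-free groups, with $L\simeq L'$ of type $F$ and $\phi(M)=r$. Identifying $L'$ with $L$ and repeating, we obtain an infinite Grothendieck chain whose terms are alternately isomorphic to $L$ and to $M$. From it we select a chain $E^r_1\le E^r_2\le\cdots$, with repetitions, such that $E^r_j\simeq M$ if $n_j=r$ and $E^r_j\simeq L$ otherwise.

Put $D_j=\prod_rE^r_j$, where $r$ runs over the finitely many finite values of the sequence. These groups form a Grothendieck chain. By \eqref{min} we have $\phi(D_j)=n_j$, and $D_j$ is of type $F$ if $n_j=\infty$. Consecutive terms have different lengths, so the inclusions are proper.\qed

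\section{Arithmetic groups over function fields}

Let $\calp$ be the pro-$3$ group
\[
\calp=\Ker\big(\SL_2(\bbf_9[[t-1]])\to\SL_2(\bbf_9)\big).
\]
By a prime we mean a monic irreducible polynomial. For a finite nonempty set $T$ of primes of $\calo=\bbf_9[t]$ with $t-1\notin T$, let $\calo_T$ be obtained from $\calo$ by inverting the elements of $T$, and put
\[
\Delta_T=\SL_2(\calo_T)\cap\calp.
\]
This is a residually-$3$ subgroup of finite index in $\SL_2(\calo_T)$. The two classical results used in \cite{Lu} take the following form for it.

\begin{thm}[Stuhler \cite{St}]\label{stuhler}
$\phi(\Delta_T)=|T|$.
\end{thm}

\begin{thm}[Serre \cite{Se}]\label{serre}
The group $\SL_2(\calo_T)$ has trivial congruence kernel. Hence
\[
\widehat{\Delta_T}=\calp\times\prod_{p\notin T\cup\{t-1\}}\SL_2(\calo_p),
\]
where $\calo_p$ is the completion of $\calo$ at the prime $p$.
\end{thm}

Each $\SL_2(\calo_p)$ is perfect, as its residue field has more than three elements. So the pro-$3$ completion of $\Delta_T$ is $\calp$, whatever $T$ is. Thus, for $T\subset T'$, the inclusion $\Delta_T\le\Delta_{T'}$ is a pro-$3$ equivalence. Theorem \ref{serre} also shows that $\Delta_T$ maps onto every finite quotient of $\Delta_{T'}$. Taking $|T|=2$ in Theorem \ref{stuhler}, we see that $\calp$ is a finitely presented pro-$3$ group.

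These groups account for the finite lengths. For the length $\infty$ we prove:

\begin{prop}\label{lattice}
For some $T$ there is a subgroup $\Lambda\le\Delta_T$ of type $F$ whose inclusion is a pro-$3$ equivalence.
\end{prop}

Put $s=t^2$ and $k=\bbf_9(s)$. Let $x\mapsto\bar x$ be the automorphism $t\mapsto-t$ of $\bbf_9(t)$ over $k$, and let $\varepsilon\in\bbf_9$ be a nonsquare. Then
\[
\mathcal D=\left\{\begin{pmatrix}x&\varepsilon y\\ \bar y&\bar x\end{pmatrix}\ \middle|\ x,y\in\bbf_9(t)\right\}
\]
is the quaternion algebra $(s,\varepsilon)$ over $k$. It is a division algebra, ramified exactly at the places $0$ and $\infty$. Let $\bG=\SL_1(\mathcal D)$, so that $\bG(k)\le\SL_2(\bbf_9(t))$. The completion $k_1$ of $k$ at $s=1$ is $\bbf_9((t-1))$, and the matrix representation above identifies $\bG(k_1)$ with $\SL_2(k_1)$. Put $\Lambda_*=\bG(k)\cap\calp$.

We shall take $\Lambda$ to be an $S$-arithmetic subgroup of $\bG$. The congruence subgroup property for such groups will not be needed. We use only the following theorem, in which all but finitely many places are inverted.

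\begin{thm}[Prasad--Rapinchuk {\cite[Theorem 4.3]{PR}}]\label{PR}
Let $\bG$ be an absolutely almost simple simply connected group over a global field, satisfying the Margulis--Platonov conjecture. Let $\mathcal V$ be a finite set of nonarchimedean places containing all those at which $\bG$ is anisotropic. Then the congruence kernel of $\bG$ with respect to the complement of $\mathcal V$ is trivial.
\end{thm}

For norm one groups of quaternion algebras, the Margulis--Platonov conjecture is a theorem \cite{Ma1}. Take $\mathcal V=\{1,0,\infty\}$. The groups $\bG(k_0)$ and $\bG(k_\infty)$ are compact, so Theorem \ref{PR} and weak approximation give
\[
\widehat{\Lambda_*}=\calp\times\bG(k_0)\times\bG(k_\infty).
\]
The abelianization of each of the last two factors is the norm one subgroup of $\bbf_{81}^*$ over $\bbf_9$ \cite{Ri}, which has order $10$. Hence \emph{the pro-$3$ completion of $\Lambda_*$ is $\calp$}.

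\subsection*{Proof of Proposition \ref{lattice}}

Let $S$ range over the finite nonempty sets of primes of $\bbf_9[s]$ other than $s$ and $s-1$. Let $T(S)$ consist of $t$ and the prime factors of $f(t^2)$ for $f\in S$, and put
\[
\Lambda_S=\bG(k)\cap\Delta_{T(S)}.
\]
A matrix in $\mathcal D$ which is integral at $t-1$ is also integral at $t+1$. So $\Lambda_*$ is the directed union of the $\Lambda_S$. We make three claims.

(a) \emph{$\Lambda_S$ is of type $F$.} It has finite index in the norm one group of an order of $\mathcal D$ over $\bbf_9[s^{\pm1},S^{-1}]$. Since $\bG$ is anisotropic over $k$, $k_0$ and $k_\infty$, it is a cocompact lattice in $\prod_{v\in S}\bG(k_v)=\prod_{v\in S}\SL_2(k_v)$, by the compactness criterion \cite[\S I.3.2]{Ma2}. An element of finite order in $\calp$ has $3$-power order, hence is unipotent, and the only unipotent element of a division algebra is $1$. So $\Lambda_S$ is torsion-free, and acts freely and cocompactly on a product of trees.

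(b) \emph{If $S\subset S'$, then $\Lambda_S$ maps onto every finite quotient of $\Lambda_{S'}$.} By strong approximation \cite[\S II.6]{Ma2}, $\Lambda_{S'}$ is dense in $\Omega=\prod_{v\in S'\setminus S}\SL_2(k_v)$. The group $\Omega$ has no proper subgroup of finite index, so every finite index subgroup $N$ of $\Lambda_{S'}$ is dense in it as well. As $\Lambda_S$ is the preimage in $\Lambda_{S'}$ of an open subgroup of $\Omega$, we get $\Lambda_{S'}=N\Lambda_S$.

(c) \emph{For all sufficiently large $S$, the pro-$3$ completion of $\Lambda_S$ is $\calp$.} Fix one set $S_0$, and let $P$ be the pro-$3$ completion of $\Lambda_{S_0}$. It is finitely generated by (a). By (b), $P$ maps onto the pro-$3$ completion of $\Lambda_S$ for each $S\supset S_0$, with kernel $K_S$, say. It also maps onto the pro-$3$ completion $\calp$ of $\Lambda_*$, with kernel $K$.

A finite quotient of $P$ in which all the $K_S$ vanish defines compatible homomorphisms on the $\Lambda_S$. It thus defines a homomorphism on $\Lambda_*$, and so factors through $\calp$. Therefore $K$ is the closure of the directed union of the $K_S$. Since $\calp$ is finitely presented, $K/\overline{K^3[K,P]}$ is finite, and so $K_S$ maps onto it when $S$ is large. As $P$ is a pro-$3$ group and $K_S$ is closed and normal, this implies $K_S=K$, which proves (c).

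The proposition follows with $\Lambda=\Lambda_S$ and $T=T(S)$, for $S$ large.\qed

\subsection*{Proof of Theorem \ref{main}}

Take $\Lambda\le\Delta_T$ from Proposition \ref{lattice}, and put $m=|T|$. Choose sets of primes $T=T_m\subset T_{m+1}\subset\cdots$, not containing $t-1$, with $|T_n|=n$. Lemma \ref{lift} gives a pro-$3$ equivalence $\Phi_1\le\Phi_2$ of finitely generated free groups, and compatible epimorphisms $\Phi_1\to\Lambda$ and $\Phi_2\to\Delta_{T_m}$. By the remarks after Theorem \ref{serre}, the composite $\Phi_2\to\Delta_{T_n}$ is a marking for every $n\ge m$. Put
\[
L=G(\Phi_1\to\Lambda),\qquad M_n=G(\Phi_2\to\Delta_{T_n})\quad(n\ge m).
\]
By Theorems \ref{functor} and \ref{stuhler}, $L<M_m<M_{m+1}<\cdots$ is a Grothendieck chain, $L$ is of type $F$, and $\phi(M_n)=n$.

The lengths below $m$ are supplied by Theorem \ref{pattern}. It gives a Grothendieck chain
\[
D<D_1<\cdots<D_{m-1}<D'
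\]
with $D,D'$ of type $F$ and $\phi(D_n)=n$. Define
\[
\Ga_\infty=D\times L,\qquad
\Ga_n=\begin{cases}D_n\times L&\text{if }1\le n<m,\\ D'\times M_n&\text{if }m\le n<\infty.\end{cases}
\]
This is a Grothendieck chain, $\Ga_\infty$ is of type $F$, and $\phi(\Ga_n)=n$ by \eqref{min}.

The chain is strictly ascending, so its union $\Ga_0$ is not finitely generated. A homomorphism from any term to a finite group extends uniquely to every later term, and hence to $\Ga_0$. So $\Ga_0$ is residually finite, and $\Ga_\infty\to\Ga_0$ is a profinite equivalence.\qed

\section{Remarks and problems}

The simplest instance of Theorem \ref{functor} is the inclusion $2\bbz<\bbz$, with each group marked by its identity map. It shows that $G(\mathrm{id}_\bbz)$, a group of type $F$, has a proper self-embedding which is a profinite equivalence. (Properness follows from Britton's lemma, as in the proof of part (b).) This answer to Grothendieck's problem for groups of type $F$ uses only \S2.

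The cohomological dimension is not a profinite invariant \cite[Proposition 1.6]{Lu}. In fact the completion does not even bound it among groups of type $F$. Fix a large set $S$ as in \S4, and an epimorphism from a finitely generated free group $\Phi$ onto $\Lambda_S$. By claims (a)--(c), as $S'$ runs through an increasing sequence of sets containing $S$, the groups $G(\Phi\to\Lambda_{S'})$ form a Grothendieck chain of groups of type $F$. They contain $\Lambda_{S'}$, which has cohomological dimension $|S'|$. This is a profinite counterpart of the pro-$p$ examples in \cite{KV}.

We have not been able to decide whether Theorem \ref{pattern} holds for \emph{every} sequence in $\{0,1,\ldots,\infty\}$, even if torsion is allowed. Theorem \ref{main} does give Grothendieck pairs with all lengths $(r,s)$, $1\le r\le\infty$, $1\le s<\infty$, and with one fixed completion. One takes $\Ga_r\times\Ga_r<\Ga_s\times\Ga_s$ if $r<s$, and $\Ga_r\times\Ga_\infty<\Ga_r\times\Ga_s$ if $r\ge s$. For the pairs $(r,\infty)$, however, our completion depends on $r$. Can it be made independent of $r$? The groups $\Delta_T$ contain infinite elementary abelian $3$-groups, so they cannot be placed inside a group of type $F$. A natural first step would be to find torsion-free groups as in Theorem \ref{main}.

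\end{document}
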